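\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\H{{\cal H}}
\def\Sg{\Sigma}
\def\ep{\epsilon}
\def\vf{\varphi}
\def\per{{\rm per}}
\def\hb{\hfill\vrule height0.18cm width0.14cm}

\title{Homoclinic Orbits and Exponential Growth of Closed Characteristics on Generic Star-shaped Hypersurfaces in ${\bf R}^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it For every $n\ge2$, we prove that a $C^\infty$-open and dense set of compact star-shaped hypersurfaces in $\R^{2n}$ carry a horseshoe. Their characteristic flows therefore have positive topological entropy, and their prime closed characteristics grow exponentially in number. This strengthens the generic existence theorems which I. Ekeland in 1984 and C. Viterbo in 1989 derived from resonance relations. We also prove that on a $C^\infty$-generic convex hypersurface every hyperbolic closed characteristic has a transverse homoclinic orbit, and that on a generic star-shaped hypersurface this holds with at most finitely many exceptions.}
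\end{abstract}

\section{Introduction and main results}

Let $n\ge2$. We write $\H_{st}(2n)$ for the set of smooth compact hypersurfaces in $\R^{2n}$ which are strictly star-shaped about the origin, with the $C^\infty$ topology, and $\H_{con}(2n)$ for the open subset of those with positive curvature. For $\Sg\in\H_{st}(2n)$, let $N_\Sg(y)$ be the outward normal vector with $N_\Sg(y)\cdot y=1$, and let $J$ be the standard complex structure. The {\it characteristic flow} on $\Sg$ is the flow of
\begin{equation}\label{1.1}
\dot y=JN_\Sg(y).
\end{equation}
A {\it closed characteristic} $(\tau,y)$ is a solution with period $\tau>0$. It is {\it prime} if $\tau$ is the minimal period, and its $k$-th iterate is $y^k=(k\tau,y)$. Solutions differing by a time shift are identified. We call $y$ {\it hyperbolic} if its linearized Poincar\'e map has no eigenvalue on the unit circle. Its mean index $\hat i(y)$ is then an integer, equal to its Conley--Zehnder index. A {\it homoclinic orbit} of $y$ is an orbit other than $y$ which tends to $y$ in both time directions. It is {\it transverse} if the stable and unstable manifolds of $y$ meet transversally along it. We put $R(\Sg)=\max_{x\in\Sg}|x|$.

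Every $\Sg\in\H_{st}(2n)$ carries a closed characteristic, by P. Rabinowitz \cite{Rab1}. Irrational ellipsoids carry exactly $n$, but finiteness is expected to be exceptional. Resonance relations were introduced to prove this. In \cite{Eke1} of 1984, I. Ekeland used them to find infinitely many closed characteristics on generic convex hypersurfaces. In \cite{Vit} of 1989, C. Viterbo found explicit identities for star-shaped hypersurfaces and drew the same conclusion, at least for even $n$; see also \cite{GiG1}. H. Liu, Y. Long and W. Wang \cite{LLW} extended these identities to the degenerate case. For multiplicity results we refer to \cite{LoZ} and \cite{CGG1}. More recent criteria for infinitely many orbits, in terms of a hyperbolic orbit or an orbit of negative mean index, are given in \cite{CGGM} and \cite{CGG2}. All these arguments proceed by contradiction from finiteness, and they give no rate of growth. A growth rate like that of the primes was obtained in \cite{FeP} for hypersurfaces in certain cotangent bundles, under a condition on the first homology.

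The classical source of rapid growth is a transverse homoclinic orbit, and the question whether such orbits exist generically goes back to Poincar\'e. For conservative systems in the $C^1$ topology it was answered in \cite{Tak2} and \cite{Xia}. For geodesic flows, G. Contreras \cite{Con} obtained horseshoes for a $C^2$-open and dense set of metrics. In the $C^\infty$ topology the answer is known for area preserving surface maps \cite{Pix}, \cite{Oli}, \cite{LCS}, and positive entropy is generic for Reeb flows in dimension three \cite{CDHR}. These proofs depend on the low dimension. In higher dimensions one can produce horseshoes near a non-hyperbolic orbit (cf. \cite{Zeh}, \cite{Con}). This does not help when all orbits are hyperbolic, and it says nothing about a given hyperbolic orbit. To our knowledge, the following results are new for every $n\ge3$, even for convex hypersurfaces.

\medskip
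{\bf Theorem 1.1.} {\it There is an open and dense subset of $\H_{st}(2n)$ such that every $\Sg$ in it carries a hyperbolic closed characteristic with a transverse homoclinic orbit. For such $\Sg$, the characteristic flow has positive topological entropy, and}
\begin{equation}\label{1.2}
\liminf_{T\to\infty}\frac1T\log{}^\#\{\hbox{prime closed characteristics }(\tau,y)\mid\tau\le T\}>0.
\end{equation}

{\bf Theorem 1.2.} {\it There is a residual subset of $\H_{st}(2n)$ such that for every $\Sg$ in it, each hyperbolic prime closed characteristic has a transverse homoclinic orbit, with at most finitely many exceptions, all of mean index $1$ or $2$. If moreover $\Sg\in\H_{con}(2n)$, there are no exceptions.}

\medskip
Both theorems rest on a connecting result in which the perturbation is explicit.

\medskip
{\bf Theorem 1.3.} {\it Let $(\tau,y)$ be a hyperbolic prime closed characteristic on $\Sg\in\H_{st}(2n)$, and suppose that
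\begin{equation}\label{1.3}
\hat i(y)\notin\{1,2\}\qquad\hbox{or}\qquad\tau>2\pi R(\Sg)^2 .
\end{equation}
Let $\chi\in C^\infty(\Sg,\R)$ vanish along $y$ together with its derivatives of order at most two, and be positive elsewhere. Put
$$\Sg_s=\{(1+s\chi(x))^{-1/2}x\mid x\in\Sg\}.$$
Then for almost every $s\in[0,1]$, the hyperbolic closed characteristic $y$ of $\Sg_s$ has a homoclinic orbit.}

\medskip
{\bf Remark 1.4.} No convexity is assumed in Theorem 1.3, and nothing is assumed about the other closed characteristics. We do not know whether (\ref{1.3}) can be dropped. Our results concern generic hypersurfaces, and they leave open the conjecture that every $\Sg\in\H_{st}(2n)$ carries at least $n$ prime closed characteristics.

\medskip
The ideas of the proofs, their sources, and the plan of the paper are as follows.

$\langle1\rangle$ In Section 2 we reduce the problem to a function on a finite dimensional sphere whose critical values are the periods. In Section 3 we show that every homology class of a sublevel set dies after a bounded increase of the level. For symplectic homology this bound is due to V. Ginzburg and J. Shon \cite{GiS}. Our proof adapts the displacement argument of Hofer and Sikorav (cf. \cite{HoZ}).

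$\langle2\rangle$ In Section 4 we prove Theorem 1.3. By the bound, each odd iterate $y^k$ is paired with a critical level within a fixed distance of $k\tau$. Such pairings were used in \cite{GiG2} and \cite{CGGM} to contradict finiteness. Here we let $s$ vary. The level $k\tau$ stays fixed, while the paired level decreases at a speed which measures the time that the corresponding orbit spends away from $y$. Since that level has only bounded room to move, this time is bounded along a subsequence of $k$, for almost every $s$. The orbits then converge to a homoclinic orbit. The differentiation step is M. Struwe's monotonicity method \cite{Str}, and it is related to K. Irie's use of spectral invariants in \cite{Iri}. Homoclinic orbits were found variationally in \cite{CES} and \cite{HoW}, and as limits of long periodic orbits in \cite{Rab2} and \cite{Tan}, under global growth conditions on the Hamiltonian.

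$\langle3\rangle$ Theorem 1.3 does not apply if all prime closed characteristics are hyperbolic, short, and of mean index $1$ or $2$. In Section 5 we exclude this case for generic periods. The argument compares a sublevel set with its $\Z_p$-fixed set, an idea taken from \cite{She} and \cite{CGG1}.

$\langle4\rangle$ In Section 6 we prove Theorems 1.1 and 1.2.

\medskip
Throughout, $S^1=\R/\Z$, $\Z_p=\Z/p\Z$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the inner product and norm of $L^2=L^2(S^1,\R^{2n})$. Integrals without limits are taken over $S^1$. The set of periods of all closed characteristics on $\Sg$ is $\per(\Sg)$.

\section{Variational structure and finite dimensional reduction}

For $x=\sum_{k\in\Z}e^{2\pi k\theta J}x_k\in W^{1,2}(S^1,\R^{2n})$, let
$$A(x)=\frac12\langle-J\dot x,x\rangle=\pi\sum_kk|x_k|^2 .$$
Let $E_N$ be spanned by the modes $|k|\le N$, let $S_N$ be its unit sphere, and let $P_N$ and $Q_N=I-P_N$ be the orthogonal projections onto $E_N$ and $E_N^\perp$. The space $E_N^\perp$ splits into a positive part $(k>N)$ and a negative part $(k<-N)$, which we indicate by the superscripts $\pm$.

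We use the saddle point reduction of Amann and Zehnder \cite{AmZ}. Let $b\in C^1(L^2,\R)$ be positively homogeneous of degree two, with $\nabla b$ Lipschitz of constant at most $\pi N$, and put $a=A-b$. For $v\in E_N$, the equation
\begin{equation}\label{2.1}
-J\dot w=Q_N\nabla b(v+w)
\end{equation}
has a unique solution $w=w(v)\in E_N^\perp\cap W^{1,2}$, by the contraction principle. It is a saddle point:
\begin{equation}\label{2.2}
a(v+w+\xi^-)\le a(v+w)\le a(v+w+\xi^+)\qquad\hbox{for all }\xi^\pm .
\end{equation}
The {\it reduced function} $\vf(v)=a(v+w(v))$ is $C^{1,1}$ and positively homogeneous of degree two. Its critical points correspond to those of $a$ under $v\mapsto v+w(v)$. If $b$ depends on a parameter, the derivative of $\vf$ in that parameter is the derivative of $a$, evaluated at $v+w(v)$. By Euler's identity, the critical points of $\vf|_{S_N}$ at level $0$ are exactly the critical points of $\vf$ on $S_N$.

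\medskip
{\bf Lemma 2.1.} {\it (i) Let $a_0,a_1$ be as above, with reduced functions $\vf_0,\vf_1$. Suppose that $e\in E_N$, $\delta\ge0$, and $a_1(x+e)\le a_0(x)-\delta$ for all $x$. Then $\vf_1(v+e)\le\vf_0(v)-\delta$ for all $v$.

(ii) Let $a_\lambda$, $\lambda\in[0,1]$, be a family as above, with $\nabla b_\lambda(x)$ continuous in $(\lambda,x)$. Suppose that no $a_\lambda$ has a nonzero critical point, and put $Y_\lambda=\{\vf_\lambda\le0\}\cap S_N$. Then $Y_0$ and $Y_1$ are joined by a chain of inclusions, each a homotopy equivalence, between sets containing $\bigcap_\lambda Y_\lambda$. For $S^1$-invariant families this holds equivariantly.}

{\bf Proof.} (i) Let $w_0=w_0(v)$ and $w_1=w_1(v+e)$ solve (\ref{2.1}) for $a_0$ and $a_1$. By (\ref{2.2}),
$$\vf_1(v+e)\le a_1(v+e+w_1^-+w_0^+)\le a_0(v+w_1^-+w_0^+)-\delta\le\vf_0(v)-\delta .$$

(ii) By compactness, there is an $\ep>0$ such that no $\vf_\lambda|_{S_N}$ has a critical value in $[-3\ep,3\ep]$. If $|\vf_\lambda-\vf_{\lambda'}|<\ep$ on $S_N$, then on $S_N$ we have
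$$Y_{\lambda'}\subset\{\vf_\lambda\le\ep\}\subset\{\vf_{\lambda'}\le2\ep\}\subset\{\vf_\lambda\le3\ep\},$$
and the composition of any two consecutive inclusions is a homotopy equivalence. Hence both $Y_\lambda$ and $Y_{\lambda'}$ include into $\{\vf_\lambda\le\ep\}$ by homotopy equivalences. It remains to subdivide $[0,1]$. \hb

\medskip
Now fix $\Sg$ and put $R=R(\Sg)$. Let $H$ be the positively homogeneous function of degree two with $\Sg=H^{-1}(1/2)$. Let $\chi$ be as in Theorem 1.3, or $\chi=0$, and extend it homogeneously of degree zero. Then $H_s=(1+s\chi)H$ defines $\Sg_s$, and $\nabla H_s=N_{\Sg_s}$ on $\Sg_s$. There is a constant $L$ such that for all $s\in[0,1]$,
\begin{equation}\label{2.3}
H_s(z)\ge\frac{|z|^2}{2R^2},\qquad|\nabla H_s(z)-\nabla H_s(z')|\le L|z-z'| .
\end{equation}
Let $LT\le\pi N$. For $0\le t\le T$, let $\vf_{t,s}$ be the reduced function of $A(x)-t\int H_s(x)$, and put
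$$X_s^t=\{v\in S_N\mid\vf_{t,s}(v)\le0\},\qquad X_s^{<c}=\bigcup_{t<c}X_s^t .$$
These sets are invariant under time shifts. With $x=v+w(v)$, we have
\begin{equation}\label{2.4}
\partial_t\vf_{t,s}(v)=-\int H_s(x)<0,\qquad\partial_s\vf_{t,s}(v)=-t\int\chi(x)H(x)\le0 .
\end{equation}
So $X_s^t$ increases with both $t$ and $s$. On the open set where $\vf_{T,s}<0<\vf_{0,s}$, define $f_s(v)\in(0,T)$ to be the unique $t$ with $\vf_{t,s}(v)=0$. This function is $C^1$ in $(v,s)$, and the $X_s^t$ play the role of its sublevel sets.

The critical points of $f_s$ at level $t$ correspond to the rays of nonzero solutions of $\dot x=tJ\nabla H_s(x)$ on $S^1$. These are the loops $x(\theta)=\rho z(t\theta)$, where $\rho>0$ and $(t,z)$ is a closed characteristic on $\Sg_s$. Since $H_s$ is constant along such a loop, (\ref{2.4}) gives
\begin{equation}\label{2.5}
\partial_sf_s(v)=-\int_0^t\frac{\chi(z(r))}{1+s\chi(z(r))}\,dr\qquad\hbox{at a critical point }v.
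\end{equation}
Such a loop avoids the origin. Hence the implicit function theorem, applied to (\ref{2.1}) in $W^{1,2}$, shows that $\vf_{t,s}(v)$ is $C^\infty$ in $(v,t,s)$ near every critical point.

\medskip
{\bf Lemma 2.2.} {\it (i) Each set $\per(\Sg_s)$ has measure zero.

(ii) In the setting of Theorem 1.3, for almost every $s\in[0,1]$ the only closed characteristics on $\Sg_s$ with period in $\tau\N$ are the iterates of $y$.}

{\bf Proof.} Part (i) is Sard's theorem for $f_s$ near its critical set. For (ii), fix $t\in\tau\N$. Consider a pair $(v,s)$ which corresponds to a closed characteristic of period $t$ that is not an iterate of $y$. There $\partial_s\vf_{t,s}(v)<0$. So near this pair, the equation $\vf_{t,s}(v)=0$ defines $s$ as a smooth function of $v\in S_N$, and all such pairs nearby are critical points of this function. Now apply Sard's theorem on countably many neighborhoods. \hb

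\medskip
{\bf Lemma 2.3.} {\it Let $(\tau,y)$ be a hyperbolic prime closed characteristic, and let $k\tau<T$. Then $y^k$ corresponds to a non-degenerate critical circle $O_k\cong S^1/\Z_k$, of Morse index
\begin{equation}\label{2.6}
m(y^k)=n(2N+1)+k\,\hat i(y)-1 .
\end{equation}
Its negative bundle is orientable if and only if $(k-1)\hat i(y)$ is even. In the setting of Theorem 1.3, the circle $O_k$ and the Hessian of $f_s$ along it do not depend on $s$.}

{\bf Proof.} At a critical point, the Hessian of $f_s$ is a positive multiple of the restriction of $\vf_{t,s}''$ to the tangent space of $S_N$, and the radial direction lies in the kernel of $\vf''_{t,s}$. By the index theorem for the saddle point reduction (Theorem 6.1.1 of \cite{Lon}), $\vf_{t,s}''$ has index $\frac12\dim E_N+i(\gamma)$ and nullity $\dim\ker(\gamma(1)-I)$. Here $\gamma$ is the linearized flow along the loop $x$, and $i$ is the Maslov-type index.

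By homogeneity, $\gamma$ carries the frame $(x,\dot x)$ into itself. Thus it is the sum of a constant path in ${\rm Sp}(2)$, which has index $-1$ and nullity $2$, and of the transverse hyperbolic path, which has index $k\hat i(y)$. This gives the non-degeneracy and (\ref{2.6}).

The $\Z_k$-fixed part of the negative space has dimension $n(2[N/k]+1)+\hat i(y)-1$, by the same formula applied to $y$. So its codimension has the parity of $(k-1)\hat i(y)$. A generator of $\Z_k$ preserves orientation exactly when this codimension is even. Finally, the $2$-jet of $H_s$ along $y$ does not depend on $s$. \hb

\section{Uniform vanishing of homology classes}

{\bf Proposition 3.1.} {\it Let $C>2\pi R^2$. There is a constant $\kappa\ge L/\pi$ with the following property. If $T\ge1$, $N\ge\kappa T$, $s\in[0,1]$ and $0<t\le T-C$, then the inclusion $X_s^t\subset X_s^{t+C}$ is null-homotopic.}

{\bf Proof.} Fix $C'\in(2\pi R^2,C)$. We first construct a loop $e$ and a weight $g$.

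A unit circle through the origin has length $2\pi$ and bounds area $\pi$. Parametrize it on a bounded interval, extend it by zero, and approximate it in $W^{1,1}\cap W^{1,2}$. This gives a Schwartz function $e_0:\R\to\R^{2n}$ with compactly supported Fourier transform such that
$$\frac{R^2}{2C'}\Big(\int_\R|\dot e_0|\Big)^2<\frac12\int_\R-J\dot e_0\cdot e_0 .$$
For large $M$, put $e(\theta)=\sum_{m\in\Z}e_0(M(\theta+m))$. By Poisson's formula, $e$ is a trigonometric polynomial of degree $O(M)$. As $M\to\infty$, the length of $e$ and $A(e)$ tend to the corresponding quantities for $e_0$. Moreover $\int|e|$ and $\|e\|^2$ are $O(1/M)$, while $\sup|\dot e|=O(M)$ and $\sup|e|=O(1)$.

Take $M$ to be a large fixed multiple of $T$, and put $h=|\dot e|+TL|e|+\eta$ with a small fixed $\eta>0$. Then
\begin{equation}\label{3.1}
\delta:=A(e)-\frac{TL}2\|e\|^2-\frac{R^2}{2C'}\Big(\int h\Big)^2>0 .
\end{equation}
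Let $g=C'h/\int h$, so that $\int g=C'$ and $\sup g=O(T)$. Choose $\kappa$ so large that $N\ge\kappa T$ implies $e\in E_N$ and $L(T+\sup g)\le\pi N$.

For a function $G(\theta)\ge0$, write $a_G(x)=A(x)-\int G\,H_s(x)$, with reduced function $\vf_G$. Let $r\ge0$ and $x'=x+re$. Then
$$A(x')-A(x)=r\langle-J\dot e,x'\rangle-r^2A(e),\qquad H_s(x)-H_s(x')\le Lr|e||x'|+\frac L2r^2|e|^2 .$$
Together with (\ref{2.3}) and (\ref{3.1}), this yields
$$a_{t+g}(x')-a_t(x)\le\int\Big(rh|x'|-\frac{g}{2R^2}|x'|^2\Big)+r^2\Big(\frac{TL}2\|e\|^2-A(e)\Big)\le-\delta r^2 ,$$
because the first integrand is at most $r^2R^2h^2/(2g)$. By Lemma 2.1 (i), we have $\vf_{t+g}(v+re)\le-\delta r^2$ for $v\in X_s^t$. In particular $v+re\ne0$. Hence
$$(v,r)\mapsto\frac{v+re}{\|v+re\|},\qquad0\le r\le\infty,$$
contracts $X_s^t$ to the point $e/\|e\|$ inside $\{\vf_{t+g}\le0\}\cap S_N$.

By Lemma 2.2 (i), we can choose $C''\in(0,C-C')$ with $t'=t+C'+C''\notin\per(\Sg_s)$. The weights
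$$G_\lambda=t+(1-\lambda)g+\lambda C'+C'',\qquad0\le\lambda\le1,$$
all have integral $t'$. A nonzero critical point of $a_{G_\lambda}$ would be a reparametrized multiple of a closed characteristic of period $t'$, so there is none. Since $G_\lambda\ge t$, all the sets $Y_\lambda$ of Lemma 2.1 (ii) contain $X_s^t$. Since $G_0\ge t+g$, the inclusion $X_s^t\subset Y_0$ is null-homotopic. Therefore so is the inclusion of $X_s^t$ into $Y_1=X_s^{t'}\subset X_s^{t+C}$. \hb

\section{Existence of homoclinic orbits}

In this section we prove Theorem 1.3, using homology with $\Z_2$ coefficients. Fix $C>2\pi R^2$, and take $C<\tau$ if $\tau>2\pi R^2$. Call $s\in[0,1]$ {\it regular} if the conclusion of Lemma 2.2 (ii) holds for it. For regular $s$, each level $l\tau<T$, $l\in\N$, contains only the critical circle $O_l$. It is then an isolated critical value, and for small $\ep>0$,
\begin{equation}\label{4.1}
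H_q(X_s^{l\tau+\ep},X_s^{l\tau-\ep})\ne0\quad\Longleftrightarrow\quad q\in\{m(y^l),\,m(y^l)+1\}.
\end{equation}

Let $k$ be odd with $c:=k\tau>C$. Put $T=c+C+1$ and fix $N\ge\kappa T$. Let $D$ be a small $S^1$-invariant negative disk bundle of $f_0$ over $O_k$, and let $D'$ be one of its fibres. Then
$$D\setminus O_k\subset X_0^{<c}\subset X_s^{<c}\qquad\hbox{for all }s\in[0,1].$$
By Lemma 2.3, $D$ is also a negative disk bundle for each $f_s$. We define a level $e_k(s)$ in two cases.

\smallskip
{\it Case (a):} $[\partial D']\ne0$ in $\widetilde H_*(X_s^{<c})$. We put
$$e_k(s)=\inf\{t\in(0,c)\mid[\partial D']\hbox{ lies in the image of }\widetilde H_*(X_s^t)\to\widetilde H_*(X_s^{<c})\}.$$

{\it Case (b):} $[\partial D']=0$ in $\widetilde H_*(X_s^{<c})$. We put
$$e_k(s)=\inf\{t>c\mid[D]=0\hbox{ in }H_*(X_s^t,X_s^{<c})\}.$$

{\bf Lemma 4.1.} {\it We have $|e_k(s)-k\tau|\le C$ for all $s$. The function $e_k$ is differentiable almost everywhere, and}
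\begin{equation}\label{4.2}
\int_0^1|e_k'(s)|\,ds\le2C .
\end{equation}

{\bf Proof.} In Case (a), the map $\widetilde H_*(X_s^t)\to\widetilde H_*(X_s^{<c})$ is zero for $t<c-C$, by Proposition 3.1. So $c-C\le e_k(s)\le c$.

In Case (b), let $\beta$ be a chain in $X_s^{<c}$ with boundary $\partial D'$. The action $S^1\times D'\to D$ is a $k$-fold covering, and $k$ is odd. So sweeping $\beta$ by the $S^1$-action shows that $[\partial D]=0$ in $\widetilde H_*(X_s^{<c})$. Hence $[D]$ lifts to a class in $\widetilde H_*(X_s^c)$, and this class vanishes in $X_s^{c+C}$ by Proposition 3.1. So $c\le e_k(s)\le c+C$.

The sets $X_s^t$ and $X_s^{<c}$ increase with $s$, while $D$ and $D'$ are fixed. Therefore Case (a) occurs on an initial subinterval of $[0,1]$ and Case (b) on its complement, either of which may be empty. On each of these intervals $e_k$ is non-increasing, with oscillation at most $C$. This gives (\ref{4.2}). \hb

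\medskip
{\bf Lemma 4.2.} {\it If $s$ is regular, then $e_k(s)\notin\tau\N$.}

{\bf Proof.} Since $c$ is an isolated critical value, $X_s^{<c}$ deformation retracts onto $X_s^{c-\ep}$, and $[D]\ne0$ in $H_*(X_s^{c+\ep},X_s^{<c})$. Thus $e_k(s)<c$ in Case (a) and $e_k(s)>c$ in Case (b). If $\tau>2\pi R^2$, then $C<\tau$, and the lemma follows from Lemma 4.1.

Otherwise $\hat i(y)\notin\{1,2\}$ by (\ref{1.3}). Suppose that $e_k(s)=l\tau$.

In Case (a) we have $l<k$. A class of degree $m(y^k)-1$ in $X_s^{l\tau+\ep}$ fails to come from $X_s^{l\tau-\ep}$. By (\ref{4.1}), $m(y^k)-1\in\{m(y^l),m(y^l)+1\}$.

In Case (b) we have $l>k$. A nonzero class of degree $m(y^k)+1$ in $H_*(X_s^{l\tau-\ep},X_s^{<c})$ vanishes in $H_*(X_s^{l\tau+\ep},X_s^{<c})$. By (\ref{4.1}), $m(y^k)+2\in\{m(y^l),m(y^l)+1\}$.

In both cases (\ref{2.6}) gives $|k-l|\,\hat i(y)\in\{1,2\}$. Hence $\hat i(y)\in\{1,2\}$, a contradiction. \hb

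\medskip
{\bf Lemma 4.3.} {\it Let $s$ be regular and interior to one of the two intervals above, and suppose that $e_k'(s)$ exists. Then $\Sg_s$ carries a closed characteristic $z$ of period $e_k(s)$ such that}
\begin{equation}\label{4.3}
\int_0^{e_k(s)}\frac{\chi(z(r))}{1+s\chi(z(r))}\,dr\le|e_k'(s)|+1 .
\end{equation}

{\bf Proof.} Put $d=e_k(s)$ and $K=|e_k'(s)|+1$. By Lemma 4.2, $d\ne c$. Suppose that the assertion fails. By (\ref{2.5}), $\partial_sf_s<-K$ on the compact, possibly empty, critical set of $f_s$ at level $d$. Choose a neighborhood $U$ of this set and $h_0>0$ such that $\partial_\sigma f_\sigma<-K$ on $U$ for $s\le\sigma\le s+h_0$.

The deformation lemma provides $\ep_0>0$ and a homotopy $\Psi_r$ of $S_N$ with the following properties: $\Psi_0={\rm id}$; the homotopy preserves every set $X_s^t$; it is stationary outside $\{|f_s-d|<|c-d|/2\}$; and
$$\Psi_1(X_s^{d+\ep_0})\subset X_s^{d-\ep_0}\cup U .$$
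Shrink $h_0$ so that $Kh_0\le\ep_0$. Since $X_s^t\subset X_{s+h}^t$, we obtain
\begin{equation}\label{4.4}
\Psi_1(X_s^{d+\ep})\subset X_{s+h}^{d+\ep-Kh}\qquad\hbox{for }0<\ep\le\ep_0,\ 0<h\le h_0 .
\end{equation}

In Case (a), apply $\Psi_1$ to a cycle in $X_s^{d+\ep}$ which represents $[\partial D']$. The new cycle represents the same class in $X_s^{<c}$, and hence in $X_{s+h}^{<c}$. In Case (b), apply $\Psi_1$ to a chain in $X_s^{d+\ep}$ whose boundary is $D$ modulo $X_s^{<c}$. This boundary is not moved, because $\Psi_r$ is stationary on $X_s^c$.

In both cases (\ref{4.4}) gives $e_k(s+h)\le d+\ep-Kh$ for all small $h>0$. Letting $\ep\to0$ and then $h\to0$, we get $e_k'(s)\le-K$. This contradicts the choice of $K$. \hb

\medskip
{\bf Proof of Theorem 1.3.} By (\ref{4.2}) and Fatou's lemma, $\liminf_k|e_k'(s)|<\infty$ for almost every $s$, where $k$ runs through the large odd integers. Fix such an $s$ which also satisfies the hypotheses of Lemma 4.3 for all these $k$. This excludes only a further null set.

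By Lemmas 4.1--4.3, there are a constant $K$ and closed characteristics $(t_k,z_k)$ on $\Sg_s$, indexed by a subsequence of $k$, such that
\begin{equation}\label{4.5}
t_k\to\infty,\qquad t_k\notin\tau\N,\qquad\int_0^{t_k}\chi(z_k(r))\,dr\le K .
\end{equation}
In particular, no $z_k$ is an iterate of $y$.

Since $y$ is hyperbolic, it has an open neighborhood $V$ in $\Sg_s$ which contains no other complete orbit. After time shifts we may assume that $z_k(0)\notin V$, and after passing to a subsequence, that $z_k(0)$ converges. Let $z$ be the orbit through the limit point. Then $z(0)\notin V$, and $z_k\to z$ uniformly on bounded intervals. Every bounded interval is shorter than $t_k$ for large $k$. So (\ref{4.5}) implies
$$\int_{-\infty}^{\infty}\chi(z(r))\,dr\le K .$$
The integrand is nonnegative and uniformly continuous, so it tends to zero as $r\to\pm\infty$. As $\chi$ vanishes only on $y$, the orbit $z$ is homoclinic to $y$. \hb

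\section{Hyperbolic closed characteristics of mean index one or two}

In this section $\chi=0$, and we write $X_N^t$ for the set $X_0^t\subset S_N$.

\medskip
{\bf Proposition 5.1.} {\it There is no $\Sg\in\H_{st}(2n)$ with finitely many prime closed characteristics $(\tau_j,y_j)$, $1\le j\le r$, such that all $y_j$ are hyperbolic, all $\hat i(y_j)$ lie in $\{1,2\}$, and the numbers $1/\tau_j$ are linearly independent over $\Q$.}

{\bf Proof.} Suppose that $\Sg$ is such a hypersurface. Call $y_j^k$ {\it good} if its negative bundle is orientable, that is, if $\hat i(y_j)=2$ or $k$ is odd. The periods of the good iterates of $y_j$ form an arithmetic progression with difference $d_j=2\tau_j/\hat i(y_j)$, along which the Morse index increases by two at each step. Let $\nu_j(t)$ be the number of these periods in $(0,t]$. Number the orbits so that $d_1>\cdots>d_r$. Different iterates have different periods.

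Fix $C$ and $\kappa$ as in Proposition 3.1. Below, $t$ is never a period, and $N\ge\kappa(t+2C+1)$. Let $\Lambda=\Z[1/2]$.

\smallskip
{\it Step 1: the cohomology of $X_N^t$.} By (\ref{2.6}), there is a $t_0>2C$, independent of $N$, with the following property. If $t\ge t_0$, $i<j$, and $y_i^k$, $y_j^l$ have periods within $2C+d_1$ of $t$, then $m(y_j^l)\ge m(y_i^k)+4$.

Take coefficients in a field of characteristic other than two. A good iterate $y_j^k$ contributes one relative class in each of the degrees $m=m(y_j^k)$ and $m+1$, and the other iterates contribute nothing. Decompose the homology of the increasing family $X_N^t$ into intervals. Each relative class of degree $q$ either begins an interval of degree $q$ or ends one of degree $q-1$. By Proposition 3.1, all intervals have length at most $C$. So for levels near $t\ge t_0$, both ends of an interval belong to iterates of the same $y_j$.

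The class of degree $m$ cannot begin an interval, since no later iterate of $y_j$ contributes in degree $m+1$. So it ends an interval, which must begin at the preceding good iterate of $y_j$. Hence exactly one interval for each $j$ contains $t$. As this holds for all the fields considered, $\widetilde H^*(X_N^t;\Lambda)$ is free on classes $U_1,\ldots,U_r$, where
\begin{equation}\label{5.1}
\deg U_j=n(2N+1)+2\nu_j(t)+\hat i(y_j)-2 .
\end{equation}
These degrees increase with $j$, with gaps of at least four.

\smallskip
{\it Step 2: equivariant models.} We use reduced $S^1$-equivariant cohomology, based at a constant loop, and write $H^*(BS^1;\Lambda)=\Lambda[u]$. The equivariant cochains of $X_N^t$ have a minimal Hirsch--Brown model (cf. \cite{AlP}). This is a complex $M(t)$ which is free over $\Lambda[u]$ on $U_1,\ldots,U_r$. Inclusions induce $\Lambda[u]$-linear chain maps which reduce modulo $u$ to the ordinary restriction maps, and whose cones compute the relative equivariant cohomology.

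Let $F_j$ be the submodule spanned by $U_1,\ldots,U_j$. For degree reasons, the differential maps $F_j$ into $F_{j-1}$. For the same reasons, the restriction map $\rho:M(t_+)\to M(t_-)$ across one critical level preserves every $F_j$.

If the iterate at that level is not good, all diagonal entries of $\rho$ are units. If it is a good iterate $y_i^k$, all diagonal entries are units except the $i$-th, which has the form $cu$ with $c\in\Lambda$. The cone of $\rho$ then has cohomology $\Lambda[u]/(cu)$, up to a shift. By the Thom isomorphism, this is $H^*(B\Z_k;\Lambda)=\Lambda[u]/(ku)$. So $c$ is a unit times $k$, and
\begin{equation}\label{5.2}
\rho(F_i)\subset kF_i+F_{i-1}.
\end{equation}
In either case $\rho$ becomes a filtered isomorphism over $\Q[u,u^{-1}]$.

Let $B_N$ be the unit sphere in the span of the modes $-N\le k\le0$. By (\ref{2.2}), $B_N\subset X_N^t$. The reduced equivariant cohomology of $B_N$ is free on one generator $U_0$, of degree $n(2N+1)+n-1$. Let
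$$\varepsilon_t:M(t)\to\Lambda[u]\,U_0$$
be the restriction map. The spaces $B_N$ and $X_N^t$ have the same $S^1$-fixed set, which consists of the constant loops. By the localization theorem (cf. \cite{AlP}), $\varepsilon_t$ induces an isomorphism in cohomology over $\Q[u,u^{-1}]$. Let $j_0$ be the least $j$ such that $\varepsilon_t$ is nonzero on some cocycle in $F_j$. By the preceding paragraph, $j_0$ is the same for all $t\ge t_0$.

\smallskip
{\it Step 3: independence of $N$.} For $N_0$ large, none of the functionals
$$A(x)-t_0\int H(P_{N_0}x+\lambda Q_{N_0}x),\qquad0\le\lambda\le1,$$
has a nonzero critical point. Indeed, critical points of norm one are bounded in $W^{1,2}$. If they existed for arbitrarily large $N_0$, a subsequence would converge to a nonzero solution of $\dot x=t_0J\nabla H(x)$, which is impossible.

Fix such an $N_0$ and let $N\ge N_0$. For $\lambda=0$, the functional is the sum of a function on $E_{N_0}$ and the quadratic form $A$ on $E_{N_0}^\perp$. By Lemma 2.1 (ii), the pair $(X_N^{t_0},B_N)$ is therefore equivariantly homotopy equivalent to the join of a fixed pair $(Y,B_{N_0})$ with the unit sphere of the modes $-N\le k<-N_0$. By the Thom isomorphism, we may take $M(t_0)$ and $\varepsilon_{t_0}$ to be independent of $N$, up to a shift of degrees. In particular, $j_0$ is independent of $N$.

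On the cocycles of $M(t_0)$, the map $\varepsilon_{t_0}$ agrees with a $\Q[u,u^{-1}]$-linear function of the coefficients of $U_{j_0},\ldots,U_r$. This function involves only finitely many rational numbers. Hence for all primes $p$ larger than some $p_0$ independent of $N$, and all $l\in\N$, the following holds:
\begin{equation}\label{5.3}
\hbox{if }\zeta\in p^lM(t_0)+F_{j_0-1}\hbox{ is a cocycle, then }p^l\hbox{ divides }\varepsilon_{t_0}(\zeta).
\end{equation}

{\it Step 4: a class of low divisibility.} By Kronecker's theorem, we can choose $\sigma>t_0$, not a rational multiple of any $\tau_j$, such that the distance $\delta_j$ from $\sigma$ back to the last good period of $y_j$ satisfies $\delta_1>\cdots>\delta_r$. Since the $d_j$ also decrease with $j$,
\begin{equation}\label{5.4}
\nu_j(\sigma)-\nu_j(\sigma')\quad\hbox{is non-decreasing in }j,\qquad\hbox{for every }0<\sigma'<\sigma .
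\end{equation}
Fix $N\ge\max\{N_0,\kappa(\sigma+2C+1)\}$. Take a homogeneous cocycle in $F_{j_0}\subset M(\sigma)$ on which $\varepsilon_\sigma$ is nonzero. Its $U_{j_0}$-coefficient is nonzero, by the minimality of $j_0$. After dividing by a power of $u$, we may assume that its degree is $\deg U_{j_0}$. Its image under $\varepsilon_\sigma$ is then $\mu u^\alpha U_0$ with $\mu\in\Lambda\setminus\{0\}$. By (\ref{5.1}),
$$2\alpha=2\nu_{j_0}(\sigma)+\hat i(y_{j_0})-n-1 .$$
Since $n\ge2$, we have
\begin{equation}\label{5.5}
\alpha<\nu_{j_0}(\sigma).
\end{equation}

Choose an odd prime $p>p_0$ which does not divide $\mu$ and satisfies $p\tau_j>t_0$ for all $j$. From now on we localize the coefficients at $p$. By the uniqueness in (\ref{2.1}), the map $x\mapsto x(p\,\cdot)$ identifies $(X_N^\sigma,B_N)$ with the $\Z_p$-fixed part of $(X_{pN}^{p\sigma},B_{pN})$. On this fixed part, $S^1$ acts through its $p$-fold covering, which pulls $u$ back to $pu$. So our cocycle gives a class on the fixed part whose restriction to $B_{pN}^{\Z_p}$ is $\mu p^\alpha u^\alpha U_0$.

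Outside the fixed part, all isotropy groups are finite of order prime to $p$. By the localization theorem, the product of our class with some power of $u$ extends to a class $\xi$ on $X_{pN}^{p\sigma}$. Restriction from $B_{pN}$ to $B_{pN}^{\Z_p}$ multiplies the generator by a power of $u$ and by the weights which are prime to $p$. Consequently
\begin{equation}\label{5.6}
\varepsilon_{p\sigma}(\xi)\hbox{ is not divisible by }p^{\alpha+1}.
\end{equation}

{\it Step 5: the contradiction.} We now work in $S_{pN}$. For $t_0\le t\le p\sigma$, put $n_j(t)=\nu_j(\sigma)-\nu_j(t/p)$. This is the number of good iterates $y_j^k$ with $p\mid k$ whose period lies in $(t,p\sigma]$. We claim that the composition of the restriction maps sends $M(p\sigma)$ into
$$\sum_jp^{n_j(t)}F_j\subset M(t).$$
This is clear for $t=p\sigma$. As $t$ decreases, the inclusion persists across a level at which no $n_j$ changes, because $\rho$ preserves every $F_j$. At a good iterate $y_i^k$ with $p\mid k$, the number $n_i$ increases by one. By (\ref{5.2}) and (\ref{5.4}),
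$$\rho(p^{n_i}F_i)\subset p^{n_i+1}F_i+p^{n_{i-1}}F_{i-1},$$
where $n_i$ and $n_{i-1}$ are the values before the crossing. This proves the claim.

At $t=t_0$ we have $n_j=\nu_j(\sigma)$, and $n_j\ge\nu_{j_0}(\sigma)$ for $j\ge j_0$. So by (\ref{5.3}), $p^{\nu_{j_0}(\sigma)}$ divides $\varepsilon_{p\sigma}(\xi)$. This contradicts (\ref{5.5}) and (\ref{5.6}). \hb

\section{Proofs of Theorems 1.1 and 1.2}

We use three standard facts.

\smallskip
(P1) {\it Local perturbations.} Let $P$ be a Poincar\'e map between small cross sections of the characteristic flow. If $Q$ is a compactly supported symplectic map which is $C^{r+1}$-close to the identity, then $P\circ Q$ is realized by a $C^r$-small perturbation of $\Sg$ inside a flow box. Indeed, in symplectic flow box coordinates the nearby hypersurfaces are graphs of time dependent Hamiltonians. See \cite{Rob} and \cite{Tak1}.

(P2) {\it Generic closed characteristics.} There is a residual set ${\cal G}\subset\H_{st}(2n)$ on which the following hold. For each prime closed characteristic, the eigenvalues of the linearized Poincar\'e map on the unit circle, if there are any, are simple and of the form $e^{\pm2\pi i\theta_1},\ldots,e^{\pm2\pi i\theta_m}$ with $1,\theta_1,\ldots,\theta_m$ independent over $\Q$ (see \cite{Rob}, \cite{Tak1}). Moreover, the reciprocals of the periods of the prime closed characteristics are independent over $\Q$. The last condition is generic because these periods can be varied independently, by multiplying $H$ by factors which are constant near the orbits concerned. Each $\Sg\in{\cal G}$ has finitely many closed characteristics below any given period.

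(P3) {\it Horseshoes.} A transverse homoclinic orbit persists under $C^1$-small changes of the vector field. By the Birkhoff--Smale theorem \cite{Sma}, it yields an invariant set on which a return map is conjugate to the shift on two symbols. This implies positive topological entropy and (\ref{1.2}).

\medskip
{\bf Lemma 6.1.} {\it Let $y$ be a hyperbolic prime closed characteristic on $\Sg$ which satisfies (\ref{1.3}). Then every neighborhood of $\Sg$ contains a hypersurface on which $y$ is still a hyperbolic closed characteristic and has a transverse homoclinic orbit.}

{\bf Proof.} By Theorem 1.3, $y$ has a homoclinic orbit $z$ on $\Sg_s$ for some arbitrarily small $s$. Take a flow box around $z(0)$ which is disjoint from $y$. The unstable manifold of $y$, followed along $z$ up to the entrance of the box, meets the entrance in a Lagrangian disk. Likewise the stable manifold meets the exit in a Lagrangian disk. If the box and the disks are small, the backward orbits of the first disk and the forward orbits of the second do not return to the box. So the two disks are unaffected by perturbations inside the box.

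Two Lagrangian subspaces can be made transverse by applying to one of them a symplectic matrix arbitrarily close to $I$. Now apply (P1) with a map $Q$ which fixes the point of $z$ and has this matrix as its derivative there. \hb

\medskip
The next lemma is a standard consequence of normal form theory. We include the argument for completeness.

\medskip
{\bf Lemma 6.2.} {\it Suppose that $\Sg\in{\cal G}$ has a non-hyperbolic closed characteristic, and let $T>0$. Then every neighborhood of $\Sg$ contains a hypersurface with a hyperbolic prime closed characteristic of period larger than $T$.}

{\bf Proof.} Fix $r$, and let $P$ be the Poincar\'e map of the given prime orbit. By (P2), we can put $P$ in Birkhoff normal form along its center directions to any finite order. This gives symplectic coordinates $(z,\zeta)\in\C^m\times\R^{2(n-1-m)}$ and a smooth symplectic germ $P_0$ with the same $(r+2)$-jet as $P$, such that $P_0$ preserves $\{\zeta=0\}$, is normally hyperbolic along it, and acts on it by
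$$z_j\mapsto e^{2\pi i\Theta_j(|z_1|^2,\ldots,|z_m|^2)}z_j,\qquad1\le j\le m .$$
By cutting off a generating function of $P^{-1}\circ P_0$ in a small ball, we make a $C^{r+1}$-small change after which $P=P_0$ near the origin.

Choose an invariant torus in $\{\zeta=0\}$, close to the origin, on which all $z_j$ are nonzero. Compose $P$ with an arbitrarily small rotation of the $z_j$, cut off away from the origin and this torus, so that the rotation vector of the torus becomes rational with a large denominator. The points of the torus are now periodic, with minimal period as large as we like. At such a point, the linearized return map is the direct sum of a hyperbolic map in the $\zeta$-directions and a shear, which is triangular and unipotent in action-angle coordinates.

Finally, compose with a symplectic map supported near this one point of the orbit, which fixes the point and has derivative ${\rm diag}(\lambda I_m,\lambda^{-1}I_m)\oplus I$ there. For $\lambda\ne1$ close to $1$, the orbit becomes hyperbolic. By (P1), all three changes are realized by a smooth, $C^r$-small perturbation of $\Sg$. Since $r$ is arbitrary, the lemma follows. \hb

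\medskip
{\bf Proof of Theorem 1.1.} By (P3), the hypersurfaces with a transverse homoclinic orbit form an open set, and they have the stated properties. It remains to approximate a given $\Sg\in{\cal G}$ by such hypersurfaces.

If $\Sg$ has a non-hyperbolic closed characteristic, Lemma 6.2 gives an arbitrarily close hypersurface with a hyperbolic prime closed characteristic satisfying the second condition in (\ref{1.3}). We then apply Lemma 6.1.

Suppose instead that all closed characteristics on $\Sg$ are hyperbolic. If none of the prime ones satisfied (\ref{1.3}), they would all have mean index $1$ or $2$ and period at most $2\pi R(\Sg)^2$. By (P2) they would be finite in number, with independent reciprocal periods. This contradicts Proposition 5.1. So one of them satisfies (\ref{1.3}), and Lemma 6.1 applies again. \hb

\medskip
{\bf Proof of Theorem 1.2.} For $T\in\N$, consider the set of those $\Sg$ on which every hyperbolic prime closed characteristic $(\tau,y)$ with $\tau\le T$ has a transverse homoclinic orbit, unless
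\begin{equation}\label{6.1}
\hat i(y)\in\{1,2\}\qquad\hbox{and}\qquad\tau\le2\pi R(\Sg)^2+1 .
\end{equation}
Let ${\cal U}_T$ be the interior of this set. We show that ${\cal U}_T$ is dense.

Let $\Sg_0\in{\cal G}$. On a small neighborhood of $\Sg_0$, every prime closed characteristic of period at most $T$ is the continuation of one of the finitely many such orbits on $\Sg_0$. The hyperbolic ones stay hyperbolic and keep their mean index. The others stay non-hyperbolic, because simple non-real eigenvalues of a symplectic matrix cannot leave the unit circle. We may assume that the hyperbolic ones which satisfy (\ref{1.3}) on $\Sg_0$ do so throughout the neighborhood, and that the remaining hyperbolic ones satisfy (\ref{6.1}) throughout it. Apply Lemma 6.1 to the former, one at a time, each time keeping the transverse homoclinic orbits already obtained. This gives a point of ${\cal U}_T$ arbitrarily close to $\Sg_0$.

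Thus ${\cal G}\cap\bigcap_T{\cal U}_T$ is residual. For $\Sg$ in this set, only orbits satisfying (\ref{6.1}) can be exceptions, and by (P2) there are finitely many of them. If $\Sg\in\H_{con}(2n)$, every closed characteristic has mean index larger than $2$ (Theorem I.7.7 of \cite{Eke2}), so there are no exceptions. \hb

\begin{thebibliography}{CGGM}

\bibitem[AlP]{AlP} C. Allday and V. Puppe, {\it Cohomological Methods in Transformation Groups}. Cambridge Univ. Press, 1993.

\bibitem[AmZ]{AmZ} H. Amann and E. Zehnder, Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations. {\it Ann. Scuola Norm. Sup. Pisa} 7 (1980).

\bibitem[CGG1]{CGG1} E. \c Cineli, V. Ginzburg and B. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

\bibitem[CGG2]{CGG2} E. \c Cineli, V. Ginzburg and B. G\"urel, Filtered symplectic homology and closed Reeb orbits. arXiv:2606.13372.

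\bibitem[CGGM]{CGGM} E. \c Cineli, V. Ginzburg, B. G\"urel and M. Mazzucchelli, Invariant sets and hyperbolic closed Reeb orbits. arXiv:2309.04576.

\bibitem[CDHR]{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman, Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy. {\it Comment. Math. Helv.} 99 (2024).

\bibitem[Con]{Con} G. Contreras, Geodesic flows with positive topological entropy, twist maps and hyperbolicity. {\it Ann. of Math.} 172 (2010).

\bibitem[CES]{CES} V. Coti Zelati, I. Ekeland and E. S\'er\'e, A variational approach to homoclinic orbits in Hamiltonian systems. {\it Math. Ann.} 288 (1990).

\bibitem[Eke1]{Eke1} I. Ekeland, Une th\'eorie de Morse pour les syst\`emes hamiltoniens convexes. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

\bibitem[Eke2]{Eke2} I. Ekeland, {\it Convexity Methods in Hamiltonian Mechanics}. Springer, 1990.

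\bibitem[FeP]{FeP} R. Fernandes and J. Pering, On the growth rate of Reeb orbits on star-shaped hypersurfaces. arXiv:2605.12463.

\bibitem[GiG1]{GiG1} V. Ginzburg and B. G\"urel, On the generic existence of periodic orbits in Hamiltonian dynamics. {\it J. Mod. Dyn.} 3 (2009).

\bibitem[GiG2]{GiG2} V. Ginzburg and B. G\"urel, Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms. {\it Duke Math. J.} 163 (2014).

\bibitem[GiS]{GiS} V. Ginzburg and J. Shon, On the filtered symplectic homology of prequantization bundles. {\it Internat. J. Math.} 29 (2018).

\bibitem[HoW]{HoW} H. Hofer and K. Wysocki, First order elliptic systems and the existence of homoclinic orbits in Hamiltonian systems. {\it Math. Ann.} 288 (1990).

\bibitem[HoZ]{HoZ} H. Hofer and E. Zehnder, {\it Symplectic Invariants and Hamiltonian Dynamics}. Birkh\"auser, 1994.

\bibitem[Iri]{Iri} K. Irie, Dense existence of periodic Reeb orbits and ECH spectral invariants. {\it J. Mod. Dyn.} 9 (2015).

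\bibitem[LCS]{LCS} P. Le Calvez and M. Sambarino, Homoclinic orbits for area preserving diffeomorphisms of surfaces. {\it Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem[LLW]{LLW} H. Liu, Y. Long and W. Wang, Resonance identities for closed characteristics on compact star-shaped hypersurfaces in $\R^{2n}$. {\it J. Funct. Anal.} 266 (2014).

\bibitem[Lon]{Lon} Y. Long, {\it Index Theory for Symplectic Paths with Applications}. Birkh\"auser, 2002.

\bibitem[LoZ]{LoZ} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$. {\it Ann. of Math.} 155 (2002).

\bibitem[Oli]{Oli} F. Oliveira, On the generic existence of homoclinic points. {\it Ergodic Theory Dynam. Systems} 7 (1987).

\bibitem[Pix]{Pix} D. Pixton, Planar homoclinic points. {\it J. Differential Equations} 44 (1982).

\bibitem[Rab1]{Rab1} P. Rabinowitz, Periodic solutions of Hamiltonian systems. {\it Comm. Pure Appl. Math.} 31 (1978).

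\bibitem[Rab2]{Rab2} P. Rabinowitz, Homoclinic orbits for a class of Hamiltonian systems. {\it Proc. Roy. Soc. Edinburgh} 114A (1990).

\bibitem[Rob]{Rob} R. C. Robinson, Generic properties of conservative systems I, II. {\it Amer. J. Math.} 92 (1970).

\bibitem[She]{She} E. Shelukhin, On the Hofer--Zehnder conjecture. {\it Ann. of Math.} 195 (2022).

\bibitem[Sma]{Sma} S. Smale, Diffeomorphisms with many periodic points. In {\it Differential and Combinatorial Topology}, Princeton Univ. Press, 1965.

\bibitem[Str]{Str} M. Struwe, Existence of periodic solutions of Hamiltonian systems on almost every energy surface. {\it Bol. Soc. Brasil. Mat.} 20 (1990).

\bibitem[Tak1]{Tak1} F. Takens, Hamiltonian systems: generic properties of closed orbits and local perturbations. {\it Math. Ann.} 188 (1970).

\bibitem[Tak2]{Tak2} F. Takens, Homoclinic points in conservative systems. {\it Invent. Math.} 18 (1972).

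\bibitem[Tan]{Tan} K. Tanaka, Homoclinic orbits in a first order superquadratic Hamiltonian system: convergence of subharmonic orbits. {\it J. Differential Equations} 94 (1991).

\bibitem[Vit]{Vit} C. Viterbo, Equivariant Morse theory for starshaped Hamiltonian systems. {\it Trans. Amer. Math. Soc.} 311 (1989).

\bibitem[Xia]{Xia} Z. Xia, Homoclinic points in symplectic and volume-preserving diffeomorphisms. {\it Comm. Math. Phys.} 177 (1996).

\bibitem[Zeh]{Zeh} E. Zehnder, Homoclinic points near elliptic fixed points. {\it Comm. Pure Appl. Math.} 26 (1973).

\end{thebibliography}

\end{document}
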